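# The field-size exponent of PMDS and MSRD codes grows linearly with the locality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linearized Reed–Solomon codes give partial MDS (PMDS) codes of length $n$ and fixed locality $r$ over fields of size $O(n^r)$. The best lower bounds for fixed locality were linear in $n$. We prove the lower bound $n^{(r+1)/2-o(1)}$ for every $r\ge2$, in every characteristic, when the rate is bounded below and the number of global parities is superpolylogarithmic. In this range the optimal exponent is therefore known to within a factor of two. For growing locality, superpolynomial fields are necessary even with one local parity. The same bound holds for linear maximum sum-rank distance (MSRD) codes over every base field.

## 1. Results

All codes are linear over $\mathbb F=\mathbb F_Q$. Logarithms are binary unless a base is shown.

A **PMDS code**, or maximally recoverable locally repairable code [2, 10], has $g$ groups of $r+a$ coordinates, where $a\ge1$. Its length is $n=g(r+a)$ and its dimension is $k=gr-h$. Its projection to each group has distance at least $a+1$, and deleting any $a$ coordinates from each group leaves a $[gr,k]$ MDS code. Here $r$ is the locality, $a$ the number of local parities per group, and $h$ the number of global parities.

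For $Q=q^m$, the sum-rank weight of a word in $(\mathbb F^r)^g$ is the sum of the $\mathbb F_q$-ranks of its $g$ blocks. An **MSRD code** has dimension $k=gr-h$ and minimum sum-rank weight $h+1$.

Martínez-Peñas [14] describes the smallest field sizes of these two families as generalizations of the MDS conjecture, and notes that even their asymptotic order is unknown.

### Previous results

**Constructions.** Linearized Reed–Solomon codes [13] are MSRD whenever $g<q$ and $m\ge r$. They and their variants give PMDS codes over fields of size
$$O(\max\{g,r+a\})^{\min\{r,h\}}.$$
This is due to Martínez-Peñas and Kschischang [15], Cai, Miao, Schwartz and Tang [5], and Gopi and Guruswami [11]. For fixed $r,a,h$, the constructions of [14] give $O(n^{h-1})$. Linear field size suffices for $h=2$, and $n^{1+o(1)}$ suffices for $(r,a,h)=(2,1,3)$ [12].

**Lower bounds.** Gopi, Guruswami and Yekhanin [12] proved that PMDS codes with $a+2\le h\le g$ satisfy
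$$Q\ge\Big(\frac g{h-1}-1\Big)\binom{r+a}{a+1}-4,$$
with variants in other ranges. Theirs is the lower bound reported in the 2026 survey [3]. It is at most linear in $n$ for bounded group size, and at most quadratic for $a=1$.

For MSRD codes, the bounds of Byrne, Gluesing-Luerssen and Ravagnani [4] and of Astore and Zullo [1] are linear in $g$ for fixed $q$ and $r$.

### New results

**Theorem.** For every integer $r_0\ge2$ and every $\varepsilon>0$ there is a constant $C$ with the following property. Suppose that a PMDS or MSRD code over $\mathbb F_Q$ has $r\ge r_0$, and put $G=\lfloor k/r\rfloor$. If $G\ge C$ and $h\ge(\log G)^C$, then
$$Q\ \ge\ G^{(r_0+1)/2-\varepsilon}.$$

**Corollary.**

1. Fix $r\ge2$ and $a\ge1$. If $k=\Omega(n)$ and $h\ge(\log n)^{\omega(1)}$, the least field size of a PMDS code satisfies
$$n^{(r+1)/2-o(1)}\le Q\le O(n^r).$$
2. If $r\to\infty$, $k/r\ge n^{\Omega(1)}$ and $h\ge(\log n)^{\omega(1)}$, then PMDS codes require $Q\ge n^{\omega(1)}$, even for $a=1$.
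3. Fix $r\ge2$, and let $g\to\infty$ with $\min\{k,h\}\ge(\log g)^{\omega(1)}$. Uniformly in $q$, the least extension degree of an MSRD code satisfies
$$\max\Big\{r,\ \Big(\frac{r+1}2-o(1)\Big)\log_q g\Big\}\le m\le r\lceil\log_q(g+1)\rceil .$$

*Proof.* Part 1 is the theorem together with [15]. Part 2 follows because $r_0$ is arbitrary.

For part 3, we use that $m\ge r$ is necessary and that duals of MSRD codes are MSRD (see [14, §2.2]). So we may assume $k\ge gr/2$ and apply the theorem. For the upper bound, take a linearized Reed–Solomon code with base field $\mathbb F_{q^t}$, where $q^t>g$. It is also MSRD over $\mathbb F_q$, since passing to a subfield cannot decrease ranks. ∎

To my knowledge, these are the first superlinear lower bounds for bounded group size and the first superpolynomial lower bounds for bounded $a$. The constructions above show that some lower bound on $h$ is needed. The theorem does not cover constant $h$, and it leaves the exact exponent between $(r+1)/2$ and $r$ open.

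### Outline

A code gives a family of simplices whose edge directions are in general position. We repeatedly project this family from randomly chosen edges. After conditioning on a little information, random edges of the projected family behave like independent points of a fixed set $X$. Initially $|X|=G$, and we show that always $|X|\le2Q$.

Projection forces $X$ to grow. In dimension $D$, the set $X$ spans roughly $|X|^D$ hyperplanes. Most of them can be described by about $D/r$ projected simplices. The triangles in a simplex severely limit the number of possible simplices. Comparing the two counts pushes $\log|X|/\log G$ towards $(r+1)/2$.

The conditioning step is the pinning method of Montanari [16] and of Raghavendra and Tan [17]. Proposition 4 is in the spirit of the container method [7, 18], which was applied to sets in general position in [6]. Lemma 2 is related to the Moore bound and to lower bounds for two-query locally decodable codes [8, 9]. None of these works is needed to check the proof.

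## 2. Systems, ensembles and sources

A *point* is an element $[v]$ of the projective space of $\mathbb F^d$. An *arc* is a set of points any $d$ or fewer of which are linearly independent.

A *frame* is a tuple $(v_0,\dots,v_r)$ in $\mathbb F^d$, up to translation. We identify it with the $d\times r$ matrix $b$ with columns $v_i-v_0$. Its *edges* are the vectors $v_i-v_j$ with $i\ne j$, or the corresponding points. Its *first edge* is $[v_1-v_0]$. For nonempty $E\subseteq\{0,\dots,r\}$, the *face* $U_E(b)$ is the span of the vectors $v_i-v_j$ with $i,j\in E$.

A **system** in dimension $d\ge r$ is a finite family of frames $(b_l)$ such that
$$\dim\sum_l U_{E_l}(b_l)=\sum_l(|E_l|-1)\quad\text{whenever the right side is at most }d.$$
We call its members *blocks*. The frames of a block are the reorderings of its vertices. We use three facts.

* **(S1)** Choosing one edge from each block gives an arc.
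* **(S2)** Take faces of distinct blocks with total dimension $d-d'$, where $d'\ge r$. Quotienting by them and discarding those blocks gives a system in dimension $d'$.
* **(S3)** The *cycle edges* of a frame are $v_1-v_0,\dots,v_r-v_{r-1},v_0-v_r$. If $b$ has rank $r$ and each cycle edge of $b'$ is a scalar multiple of the corresponding edge of $b$, then $b'\in\mathbb Fb$.

The first two are immediate. For (S3), the only linear relation among the cycle edges of $b$ is that their sum is zero, so all the scalars are equal.

**Lemma 1.** A PMDS or MSRD code with $k\ge r$ gives a system with $\lfloor k/r\rfloor$ blocks in every dimension $d$ with $r\le d\le h$.

*Proof.* We first find $g$ blocks in dimension $h$. Let $\mathcal C$ be the code and let $e_{l,j}$ denote the standard basis vectors.

In the PMDS case, keep $r+1$ coordinates in each group. Each local code is then an $[r+1,r]$ MDS code. After scaling coordinates, it is the sum-zero code. Let $Z$ be the product of these local codes. In the $h$-dimensional space $Z/\mathcal C$, let $v_{l,j}$ be the image of $e_{l,j}-e_{l,0}$.

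A violation of the system condition would give a nonzero codeword supported on the sets $E_l$. Delete one coordinate of $E_l$ from each group. The word remains nonzero, because its local sums vanish. It now has weight at most $h$ in an MDS code of distance $h+1$, which is impossible.

In the MSRD case, put $v_{l,0}=0$ and let $v_{l,j}$ be the image of $e_{l,j}$ in $\mathbb F^{gr}/\mathcal C$. A violation would give a nonzero codeword whose $l$th block is an $\mathbb F$-linear combination of $|E_l|-1$ vectors over $\mathbb F_q$. Its sum-rank weight would be at most $h$, which is impossible.

Finally, (S2) reduces the dimension to $d$ and leaves at least $g-\lceil h/r\rceil=\lfloor k/r\rfloor$ blocks. ∎

**Conventions.** Keeping $r_0+1$ vertices of each block preserves the system condition. So from now on we write $r$ for the constant $r_0$. We let $G\to\infty$, put $\gamma=\log G$, and assume $Q\le G^{(r+1)/2}$, since otherwise the theorem holds. Implied constants depend only on $r$ and $\varepsilon$.

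A dimension $d$ is *admissible* if $r\mid d$ and $\gamma^3\le d\le\gamma^{O(1)}$. Put $\ell=\lfloor r\gamma\rfloor+1$. Then $2^\ell>G^r$, and $\ell^2=o(d)$ for admissible $d$. Distances between distributions are total variation distances.

An **ensemble** is a random *weighted system*: a system with a probability distribution on its frames. We require that, in every outcome, each block has total weight at most $\gamma^{O(1)}/G$. *Samples* of an ensemble are obtained by drawing the weighted system once and then drawing frames from it independently. Any $\gamma^{O(1)}$ samples come from distinct blocks with probability at least $1-\gamma^{O(1)}/G$.

A **source of size $M$** in dimension $d$ is an ensemble for which there is a fixed distribution $\nu$ on frames such that:

* the law of $d^4$ samples is within $O(d^{-3})$ of $\nu^{\otimes d^4}$;
* under $\nu$, the first edge is uniform on a set $X$ of $M$ points.

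A fixed system with $G$ blocks gives a source of size $G$: give weight $1/G$ to one frame of each block.

## 3. Two lemmas about arcs

Let $X$ and $Y$ be sets of points. Call $x\in X$ *$s$-active for $Y$* if there is $x'\in X\setminus\{x\}$ such that, for suitable representatives, $x'-x$ is a linear combination of at most $s$ points of $Y$.

**Lemma 2.** Let $(Y_i)$ be disjoint subsets of an arc in dimension $d$. Suppose that $|X|=M<2^\ell$, $s\ge1$ and $8s\ell\le d$. Then there are at most $21s\ell M$ pairs $(x,i)$ such that $x$ is $s$-active for $Y_i$.

*Proof.* Suppose there are more. For each $i$, join $x$ and $x'$ when they are related as in the definition. A minimal edge cover partitions the active vertices into stars with at least two vertices each. A star with $t$ vertices contains $\lfloor t/2\rfloor\ge t/3$ disjoint pairs of vertices. The two points of each pair have representatives differing by a nonzero combination of at most $2s$ points of $Y_i$. Make these pairs edges of colour $i$.

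We obtain a properly edge-coloured multigraph on $X$ with more than $7s\ell M$ edges. Repeatedly deleting vertices of small degree leaves a nonempty subgraph of minimum degree at least $7s\ell$. Fix a vertex of this subgraph and a representative $x_0$ of it.

Since $8s\ell\le d$, the vector $x_0$ has at most one expression using at most $4s\ell$ points of the arc. If there is one, forbid the at most $4s\ell$ colours that occur in it.

There are at least $(7s\ell-4s\ell-\ell)^\ell\ge(2\ell)^\ell$ walks of length $\ell$ from $[x_0]$ that use distinct, unforbidden colours. A walk is determined by its colour sequence. So these walks have at least $(2\ell)^\ell/\ell!\ge2^\ell>M$ different colour sets, and two walks with different colour sets have the same endpoint.

Adding the differences along these two walks gives
$$x_0+u=c(x_0+u'),\qquad c\ne0.$$
Each of $u,u'$ involves at most $2s\ell$ points of the arc, and involves exactly the colours of its walk. Hence $(c-1)x_0=u-cu'$ is a combination of at most $4s\ell$ points, with a nonzero coefficient in an unforbidden colour. It is nonzero by the arc property, so $c\ne1$. This contradicts the choice of the forbidden colours. ∎

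**Lemma 3.** Let a source in admissible dimension $d$ have size $M$ and point set $X$. Then $M\le2Q$. Moreover, with probability $1-o(1)$, $d-1$ independent uniform points of $X$ span a hyperplane containing no other point of $X$.

*Proof.* By (S1) and the definition of a source, $X$ has the following property, which is all we use.

> $(*)$ Except with probability $\tau=O(d^{-3})$, $d^4$ independent uniform points of $X$ are distinct and form an arc.

Assume first that $M\le G^r$. Draw $p_1,\dots,p_{d-1}$ from $X$. They span a hyperplane $H$ except with probability $\tau$. The *support* of a point of $H$ is the set of indices occurring in its expansion in the $p_i$. Call the points of $X\cap H$ other than the $p_i$ *extra*.

*Small supports.* Let $\beta$ be the probability that a uniform point of $X$ is $\ell$-active for a list of $d-2$ further independent uniform points. Draw $d^2$ such lists. Except with probability $\tau$, they are disjoint subsets of an arc. Lemma 2 therefore gives
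$$\beta\le\tau+21\ell^2/d^2.$$
If an extra point has support of size at most $\ell$, then some $p_i$ is $\ell$-active for the others. This has probability at most $d\beta=o(1)$.

*Large supports.* Let $\alpha$ be the expected fraction of $X\cap H$ having support of size greater than $\ell$. Count the fraction as zero if the $p_i$ are linearly dependent. We show that $\alpha\le d\tau$.

Draw $x,p_1,\dots,p_{d^2}$ independently from $X$. For a $(d-1)$-subset $S\subseteq[d^2]$, let $H_S$ be the span of $(p_i)_{i\in S}$. Put
$$Z_S=\frac{M}{|X\cap H_S|}$$
if $H_S$ is a hyperplane, $x\in H_S$, and the support $R_S\subseteq S$ of $x$ has size greater than $\ell$. Otherwise put $Z_S=0$. Then $\mathbb EZ_S=\alpha$. For any $S,S'$,
$$Z_SZ_{S'}\le\sum_{i\in S\setminus S'}Z_S\mathbf 1[i\in R_S]\,Z_{S'}+M\,Z_S\mathbf 1[R_S\subseteq S'].$$

For a term of the sum, fix all points except $p_i$. This fixes $Z_{S'}$ and the span $H'$ of $x$ and $(p_j)_{j\in S\setminus\{i\}}$. The factor $Z_S\mathbf 1[i\in R_S]$ is nonzero only if $p_i\in H'$ and $H_S=H'$. Its conditional expectation is thus at most $1$, and the term has expectation at most $\alpha$.

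For the last term, a uniform $S'$ contains a given set of size greater than $\ell$ with probability at most $d^{-\ell}\le1/M$. So this term has average expectation at most $\alpha$.

The average $Z$ of the $Z_S$ therefore satisfies $\mathbb EZ=\alpha$ and $\mathbb EZ^2\le d\alpha$. By Cauchy–Schwarz, $\Pr[Z>0]\ge\alpha/d$. But $Z>0$ implies that $d$ of the drawn points are dependent. Hence $\alpha\le d\tau$.

If extra points exist and all have large support, they make up at least a $1/d$ fraction of $X\cap H$. This has probability at most $d\alpha\le d^2\tau=o(1)$. Together with the bound for small supports, this proves the assertion about hyperplanes.

*The size bound.* For some choice of $p_1,\dots,p_{d-2}$, at least $(1-o(1))M$ choices of $p_{d-1}$ give a hyperplane without extra points. These hyperplanes are distinct and contain a common subspace of codimension two. Thus $(1-o(1))M\le Q+1$, and so $M\le2Q$.

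Finally, suppose $M>G^r$. By averaging, some $G^r$-element subset of $X$ satisfies $(*)$ with $\tau+d^8/G^r$ in place of $\tau$. The case already proved gives $G^r\le2Q\le2G^{(r+1)/2}$, which is false for large $G$. ∎

## 4. Containers for frames

**Proposition 4.** Given an ensemble in admissible dimension $d$, there exist

* a source in dimension $d$, of some size $M$;
* a number $\Delta$ with $2\le\Delta\le\gamma^{O(1)}M/G$;
* a list of at most $2^{d^{32}}$ pairs $(X,\mathcal B)$, where $X$ is a set of points and $\mathcal B$ is a set of rank-$r$ frames with all edges in $X$,

with the following properties.

(a) For each pair, $|X|\le M$, and every hyperplane contains at most $\Delta$ points of $X$.

(b) Each $\mathcal B$ has at most $M\Delta^r$ members up to scalar multiples.

(c) One can assign a pair to each outcome of the ensemble so that a sample lies in the assigned $\mathcal B$ with probability $1-O(d^{-2})$.

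*Proof.* Let $\omega=\gamma^{O(1)}/G$ bound the block weights. Spread the weight of each block evenly over its reorderings. Our sets $\mathcal B$ will be closed under reordering, so this does not affect (c).

**Step 1: conditioning.** Let $B_1,B_2,\dots$ be samples. There are $Q^{rd}\le2^{d^2}$ frames in all. The conditional Shannon entropies
$$\eta_i=\mathrm H(B_{i+1}\mid B_1,\dots,B_i)$$
lie in $[0,d^2]$, and they are nonincreasing by exchangeability.

Put $N=d^9$. Among $j=0,N,\dots,(d^{21}-1)N$, one value satisfies $\eta_j-\eta_{j+N}\le d^{-19}$. Let $\theta=(B_1,\dots,B_j)$. It takes at most $2^{d^{32}}$ values.

Let $\nu_\theta$ be the law of $B_{j+1}$ given $\theta$. The relative entropy of the conditional law of $(B_{j+1},\dots,B_{j+N})$ with respect to $\nu_\theta^{\otimes N}$ has expectation
$$\sum_{i=0}^{N-1}(\eta_j-\eta_{j+i})\le d^{-10}.$$
By Pinsker's and Jensen's inequalities, the expected distance between these laws is at most $d^{-5}$. Call $\theta$ *good* if the distance is at most $d^{-3}$. This has probability at least $1-d^{-2}$.

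In Steps 2–4, fix a good $\theta$ and condition the ensemble on it. Then $B_{j+1},B_{j+2},\dots$ are samples of the conditioned ensemble.

**Step 2: the point set.** All edges of a sample have the same law $\mu$. By (S1), each point has mass at most $\omega$, and each hyperplane has mass at most $d\omega$.

List all points as $x_1,x_2,\dots$ in order of decreasing mass, and put $K=d^4$. Let $M_\theta$ be the largest $i$ with $\mu(x_i)\ge1/(Ki)$. Let $X$ consist of the first $M_\theta$ points. Since $\sum_{i\le Q^d}1/i\le d^2$, this index exists, and
$$\mu(X)\ge1-d^{-2},\qquad \mu(x)\ge\frac1{KM_\theta}\quad(x\in X).$$
Every hyperplane therefore contains at most $\Delta_\theta:=d^5\omega M_\theta$ points of $X$. Also $\omega M_\theta\ge1/2$, so $\Delta_\theta\ge2$.

**Step 3: a source of size $M_\theta$.** Accept a sample with first edge $x\in X$ with probability $1/(KM_\theta\mu(x))$, and reject samples with first edge outside $X$. Under $\nu_\theta$, acceptance has probability $1/K$. The law $\nu^*$ of an accepted frame has first edge uniform on $X$.

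Among $N$ independent draws from $\nu_\theta$, at least $d^5/2$ are accepted except with probability $O(d^{-5})$, by Chebyshev's inequality. Since $\theta$ is good, the same holds for $N$ samples except with probability $O(d^{-3})$. For the same reason, the first $d^4$ accepted samples have law within $O(d^{-3})$ of $(\nu^*)^{\otimes d^4}$.

Let $A$ be the acceptance probability given the weighted system. If $A<1/(4K)$, then by Markov's inequality fewer than $d^5/2$ of the $N$ samples are accepted with conditional probability at least $1/2$. Hence $\Pr[A<1/(4K)]=O(d^{-3})$.

Whenever $A\ge1/(4K)$, replace the weights by the weights conditioned on acceptance. Otherwise leave them unchanged. The resulting ensemble has block weights at most $4K\omega$. Its first $d^4$ samples can be coupled to equal the first $d^4$ accepted samples, except with probability $O(d^{-3})$. So it is a source of size $M_\theta$, and Lemma 3 gives $M_\theta\le2Q<2^\ell$.

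**Step 4: counting frames.** Return to the weights of Step 2. For $y\in X$, let $\Gamma(y)$ be the set of $x\in X\setminus\{y\}$ such that the line $xy$ contains a third point of $X$. Every such $x$ is $1$-active for $\{y\}$.

In a given outcome, choose from each block that has an edge in $X$ such an edge $y$ maximizing $|\Gamma(y)|$. The chosen points form an arc. By Lemma 2, their values $|\Gamma(y)|$ sum to at most $21\ell M_\theta\le dM_\theta$. Averaging over outcomes gives
$$\sum_{y\in X}\mu(y)|\Gamma(y)|\le d\omega M_\theta=d^{-4}\Delta_\theta.$$

Let $\mathcal B$ consist of the rank-$r$ frames all of whose edges $y$ lie in $X$ and satisfy $|\Gamma(y)|\le\Delta_\theta$. By Markov's inequality and a union bound over the edges, a sample lies in $\mathcal B$ with probability $1-O(d^{-2})$.

Let $u_0,\dots,u_r$ be the cycle edges of a frame in $\mathcal B$. The vector $u_i+u_{i+1}$ is also an edge, and it gives a third point on the line through $[u_i]$ and $[u_{i+1}]$. So $[u_{i+1}]\in\Gamma([u_i])$. There are thus at most $M_\theta\Delta_\theta^r$ choices for $([u_0],\dots,[u_r])$. By (S3), each determines the frame up to a scalar.

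To finish, list the pairs obtained from all good $\theta$. Let $M$ be the largest $M_\theta$, and put $\Delta=d^5\omega M$. Assign to each outcome a pair whose set $\mathcal B$ has the largest weight. This does at least as well as choosing the pair through $\theta$, so (c) holds. ∎

## 5. Projection makes sources grow

**Proposition 5.** Let $d$ be admissible and let $D=d^{32}$. If there is a source of size $M$ in dimension $D$, then there is a source of size $M'$ in dimension $d$ with
$$r\log M\le(r+2)\log M'-(r+1)\gamma+o(\gamma).$$

*Proof.* Let $X$ be the point set of the given source, and put $t=D\lceil\gamma\rceil$.

Draw the weighted system. Draw frames $c_1,\dots,c_{D-1}$ in turn, each conditioned to come from a new block. Then draw $b_1,\dots,b_t$ independently, conditioned to avoid those $D-1$ blocks. This experiment is within distance $o(1)$ of taking $D-1+t$ ordinary samples.

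Let $x_i$ be the first edge of $c_i$. By a fixed rule, choose a surjection
$$\pi:\mathbb F^D\to\mathbb F^d,\qquad \ker\pi=\langle x_1,\dots,x_{D-d}\rangle,$$
whose first coordinate $f$ has kernel $\langle x_1,\dots,x_{D-1}\rangle$.

Discard the blocks of all the $c_i$, apply $\pi$ to the other blocks, and renormalize the weights. By (S2), this defines an ensemble in dimension $d$, with samples $\pi b_1,\dots,\pi b_t$. Apply Proposition 4 to it. We obtain a source of size $M'$, a number $\Delta$, and an assigned pair $(X',\mathcal B)$. Call $j$ *bad* if $\pi b_j\notin\mathcal B$.

For a linear functional $\phi$ and a frame $b$, regard $\phi b$ as a vector in $\mathbb F^r$. Define the linear space
$$\mathcal F=\{\phi\in(\mathbb F^D)^*:\ fb_j\wedge\phi b_j=0\text{ for all }j\le t\}.$$

**Claim.** With probability $1-o(1)$, all of the following hold.

1. $X\cap\ker f=\{x_1,\dots,x_{D-1}\}$.
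2. The columns of $b_1,\dots,b_{D/r}$ form a basis of $\mathbb F^D$.
3. At most $D\gamma^2/d^2$ indices are bad.
4. $\dim\mathcal F\le1+D/\sqrt\gamma$.

Item 1 is Lemma 3. Item 2 holds whenever these frames come from distinct blocks. Item 3 follows from Markov's inequality, since the expected number of bad indices is $O(D\gamma/d^2)$.

For item 4, we may work with ordinary samples and disregard the event that two of the $c_i$ share a block. Fix $i$, and condition on the weighted system and on all $c_{i'}$ with $i'\ne i$. Let $A_i$ be the two-dimensional space of functionals vanishing on their first edges. It contains $f$. Let $\mathcal Q_i$ be the span of the vector-valued functions
$$b\longmapsto\psi b\wedge\phi b,\qquad \psi\in A_i,\ \phi\in(\mathbb F^D)^*.$$
This space has dimension at most $2D$, and it does not depend on $c_i,b_1,\dots,b_t$.

Call one of the $t+1$ frames $c_i,b_1,\dots,b_t$ *exposed* if some function in $\mathcal Q_i$ is nonzero on it and zero on the other $t$. The witnessing functions are linearly independent, so at most $2D$ frames are exposed. The $t+1$ frames are conditionally independent and identically distributed. Hence $c_i$ is exposed with probability at most $2D/t\le2/\gamma$. With probability $1-o(1)$, at most $D/\sqrt\gamma$ of the $c_i$ are exposed.

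Suppose that $c_i$ is not exposed and $\phi\in\mathcal F$. Then $fc_i\wedge\phi c_i=0$. Moreover $fc_i\ne0$, because a two-dimensional face of $c_i$ and the other $D-2$ first edges span $\mathbb F^D$. So $\phi c_i$ is a multiple of $fc_i$, and $\phi$ vanishes on $x_i$. Since the $x_i$ are linearly independent, item 4 follows.

**Describing $f$.** Assume items 1–4. We describe $f$ to a decoder who knows $b_1,\dots,b_t$ and the list from Proposition 4.

*Stage 1.* Send the index of $(X',\mathcal B)$, using $O(D)$ bits. Send the bad indices $j$ and their matrices $\pi b_j$. By item 3, this uses $O(d\gamma\cdot D\gamma^2/d^2)=O(D)$ bits.

*Stage 2.* For each remaining $j\le D/r$, send $\pi b_j$ up to a scalar. By Proposition 4(b), this uses at most $(D/r)\lceil\log(M'\Delta^r)\rceil$ bits.

The decoder now knows the linear space
$$\mathcal W=\{\pi'\in\operatorname{Hom}(\mathbb F^D,\mathbb F^d):\ \pi'b_j\in\mathbb F\,\pi b_j\text{ whenever }j\le D/r\text{ or }j\text{ is bad}\}.$$
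It contains $\pi$. By item 2, its dimension is at most $D/r$.

*Stage 3.* While some edge $v$ of some $b_j$ has $e:=\dim(\mathcal Wv)\ge2$, take the first such edge and send the point $[\pi v]$. The index $j$ is not bad, so this point lies in $X'$ and in the subspace $\mathcal Wv$, which the decoder knows.

If $e<d$, there are at most $\Delta$ possibilities by Proposition 4(a). If $e=d$, there are at most $M'\le2Q\le\Delta^{d-1}$. In both cases $(e-1)\lceil\log\Delta\rceil$ bits suffice.

Replace $\mathcal W$ by $\{\pi'\in\mathcal W:\pi'v\in\mathbb F\,\pi v\}$. This keeps $\pi$ and reduces the dimension by exactly $e-1$. So the whole stage uses at most $(D/r)\lceil\log\Delta\rceil$ bits.

*Stage 4.* Now $\mathcal Wv=\mathbb F\,\pi v$ for every edge $v$ of every $b_j$. By (S3), $\pi'b_j\in\mathbb F\,\pi b_j$ for all $\pi'\in\mathcal W$ and all $j$. The first coordinates of the members of $\mathcal W$ therefore form a subspace of $\mathcal F$. This subspace contains $f$ and is known to the decoder. By item 4, sending $f$ takes $O(D\sqrt\gamma)$ bits.

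The total length is at most a deterministic quantity
$$\Lambda=\frac Dr\big(\log M'+(r+1)\log\Delta\big)+o(D\gamma).$$

**Counting.** For each value of $(b_1,\dots,b_t)$, fewer than $2^{\Lambda+1}$ functionals can be decoded from such messages. By item 1, $f$ determines $(x_1,\dots,x_{D-1})$ up to order. So with probability $1-o(1)$, this tuple lies in a set of size at most $2^{\Lambda+1}D!$ that depends only on the $b_j$.

On the other hand, $D+t\le D^4$. By the definition of a source, the joint law is within $o(1)$ of one in which the tuple is uniform on $X^{D-1}$ and independent of the $b_j$. Consequently
$$M^{D-1}\le2^{\Lambda+2}D!.$$
Since $\log D=o(\gamma)$ and $\log M=O(\gamma)$, this gives
$$r\log M\le\log M'+(r+1)\log\Delta+o(\gamma).$$
Substituting $\log\Delta\le\log M'-\gamma+o(\gamma)$ completes the proof. ∎

## 6. Proof of the theorem

Choose a constant $T$ with
$$\Big(\frac r{r+2}\Big)^T\frac{r-1}2<\frac\varepsilon2.$$
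Put $d_T=r\lceil\gamma\rceil^3$ and $d_{i-1}=d_i^{32}$ for $i=T,\dots,1$. All these dimensions are admissible. If $C$ is large enough, then $d_0\le\gamma^C\le h$.

The proof of Lemma 1 gives a system in dimension $h$. Quotient by faces of total dimension $h-d_0$, as in that proof, and keep $r_0+1$ vertices in each of $G$ remaining blocks. The result is a system in dimension $d_0$, and hence a source of size $M_0=G$.

Apply Proposition 5 a total of $T$ times. We obtain sources of sizes $M_i=G^{\alpha_i}$ in dimensions $d_i$, with $\alpha_0=1$ and
$$\frac{r+1}2-\alpha_i\le\frac r{r+2}\Big(\frac{r+1}2-\alpha_{i-1}\Big)+o(1).$$
Thus $\alpha_T\ge(r+1)/2-\varepsilon/2-o(1)$. Lemma 3 gives $M_T\le2Q$. Therefore $Q\ge G^{(r+1)/2-\varepsilon}$ for all sufficiently large $G$. ∎

## References

1. V. Astore and F. Zullo, *On the length of maximum sum-rank distance codes*, arXiv:2610.23633.
2. M. Blaum, J. L. Hafner and S. Hetzler, *Partial-MDS codes and their application to RAID type of architectures*, IEEE Trans. Inf. Theory, 2013.
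3. J. Brakensiek and V. Guruswami, *Maximal recoverability: a nexus of coding theory*, arXiv:2602.22042.
4. E. Byrne, H. Gluesing-Luerssen and A. Ravagnani, *Fundamental properties of sum-rank-metric codes*, IEEE Trans. Inf. Theory, 2021.
5. H. Cai, Y. Miao, M. Schwartz and X. Tang, *A construction of maximally recoverable codes with order-optimal field size*, arXiv:2011.13606.
6. Y. Chen, X. Liu, J. Nie and J. Zeng, *Random Turán and counting results for general position sets over finite fields*, arXiv:2309.07744.
7. J. Balogh, R. Morris and W. Samotij, *Independent sets in hypergraphs*, J. Amer. Math. Soc., 2015.
8. Z. Dvir and A. Shpilka, *Locally decodable codes with two queries and polynomial identity testing for depth 3 circuits*, SIAM J. Comput., 2007.
9. O. Goldreich, H. Karloff, L. Schulman and L. Trevisan, *Lower bounds for linear locally decodable codes and private information retrieval*, Comput. Complexity, 2006.
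10. P. Gopalan, C. Huang, B. Jenkins and S. Yekhanin, *Explicit maximally recoverable codes with locality*, arXiv:1307.4150.
11. S. Gopi and V. Guruswami, *Improved maximally recoverable LRCs using skew polynomials*, arXiv:2012.07804.
12. S. Gopi, V. Guruswami and S. Yekhanin, *Maximally recoverable LRCs: a field size lower bound and constructions for few heavy parities*, arXiv:1710.10322.
13. U. Martínez-Peñas, *Skew and linearized Reed–Solomon codes and maximum sum rank distance codes over any division ring*, arXiv:1710.03109.
14. U. Martínez-Peñas, *A general family of MSRD codes and PMDS codes with smaller field sizes from extended Moore matrices*, arXiv, November 2020.
15. U. Martínez-Peñas and F. R. Kschischang, *Universal and dynamic locally repairable codes with maximal recoverability via sum-rank codes*, arXiv:1809.11158.
16. A. Montanari, *Estimating random variables from random sparse observations*, Eur. Trans. Telecommun., 2008.
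17. P. Raghavendra and N. Tan, *Approximating CSPs with global cardinality constraints using SDP hierarchies*, SODA 2012.
18. D. Saxton and A. Thomason, *Hypergraph containers*, Invent. Math., 2015.
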